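# Langlands parameters of distinguished representations of $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local conjecture of Sakellaridis and Venkatesh at the level of Fargues–Scholze parameters, for every affine homogeneous wavefront spherical variety of a split $p$-adic group. This includes all symmetric spaces of such groups, with no restriction on $p$ or on the depth. More generally, for any reductive subgroup $H$ of any reductive group $G$, we construct a subgroup of ${}^LG$ through which, up to an explicit twist, the parameter of every $H$-distinguished representation factors. Its identity component is determined by a piecewise linear function on the cocharacters of $H$.

## 1. Results

Let $F$ be a finite extension of $\mathbb Q_p$, with Weil group $W_F$ and residue field of order $q$. Fix $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $G$ be a connected reductive $F$-group, and write ${}^LG=\hat G\rtimes Q$ with $Q$ a finite quotient of $W_F$. Fargues and Scholze [FS] attach to every irreducible smooth representation $\pi$ of $G(F)$ a semisimple parameter $\varphi_\pi:W_F\to{}^LG$.

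For $H\subset G$, say that $\pi$ *occurs on* $H\backslash G$ if it is a subquotient of $C^\infty(H(F)\backslash G(F))$ or is weakly contained in $L^2(H(F)\backslash G(F))$. Every $H(F)$-distinguished representation occurs.

Suppose $G$ is split and $X=H\backslash G$ is spherical. Let $\hat G_X\subset\hat G$ be the image of the dual group of $X$ [SV, KS], and let $L$ be the Levi subgroup attached to $X$. Sakellaridis and Venkatesh conjecture that $L^2(X(F))$ is supported on Arthur packets whose parameters factor through $\hat G_X\times \mathrm{SL}_2\to\hat G$ [SV, Conjectures 1.3.1, 16.2.2]. The diagonal torus of this $\mathrm{SL}_2$ maps by $2\rho_L$. We prove the factorization that this predicts for semisimple parameters.

**Theorem A.** *Let $G$ be split and let $X=H\backslash G$ be an affine wavefront spherical variety, for example a symmetric space. If $\pi$ occurs on $H\backslash G$, or lies in the support of $L^2(X(F))$, then up to conjugacy*
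$$\varphi_\pi(w)=\varphi_X(w)\cdot(2\rho_L)(|w|^{1/2})$$
*for a homomorphism $\varphi_X:W_F\to\hat G_X$.*

This follows from a theorem that assumes neither that $G$ is split nor that $X$ is spherical. Let $H\subset G$ be connected reductive, and choose maximal tori $T_H\subset T$ over $\bar F$. Fix an ${}^LG$-invariant form on $\operatorname{Lie}\hat G$ that is rational and positive definite on $X_*(\hat T)_{\mathbb R}$. Use it to identify that space with $X^*(\hat T)_{\mathbb R}=X_*(T)_{\mathbb R}$. Write $W$ for the Weyl group, $\mu^+$ for the dominant conjugate of $\mu$, and $\lambda^*=(-\lambda)^+$. For $\mu\in X_*(T_H)_{\mathbb R}$ put
$$d_G(\mu)=\tfrac12\sum_{\alpha\in\Phi(G)}|\langle\alpha,\mu\rangle|,\qquad \delta(\mu)=2d_H(\mu)-d_G(\mu).$$
The condition $\delta\le0$ is the temperedness criterion of Benoist and Kobayashi [BK].

**Theorem B.** *There are a subgroup ${}^LK\subset{}^LG$ surjecting onto $Q$, with $K={}^LK\cap\hat G$ connected reductive, and a dominant rational cocharacter $\nu$ of $\hat T$ commuting with ${}^LK$, with the following properties.*

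1. *If $\pi$ occurs on $H\backslash G$, then up to conjugacy $\varphi_\pi(w)=\varphi_K(w)\,\nu(|w|^{1/2})$ for a homomorphism $\varphi_K:W_F\to{}^LK$.*
2. *If $\delta\le0$, then $\nu=0$. Otherwise $|\nu|=\max\delta(\mu)/|\mu|$, and $\mu^+\in\mathbb R_{>0}\nu$ for every maximizer $\mu$.*
3. *$K$ is spherical in $M=Z_{\hat G}(\nu)$. The irreducible representation of $M$ of highest weight $\eta$ has a nonzero $K$-fixed vector if and only if, for $n$ large and divisible, some $\mu\in X_*(T_H)$ satisfies $\mu^+=\eta+n\nu$ and $\delta(\mu)=(\nu,\mu^+)$.*

A smooth affine spherical variety is determined by its weight monoid [Lo]. So (2) and (3) determine $(K,\nu)$ up to conjugacy.

**Theorem C.** *If $X=H\backslash G$ is spherical, then after conjugation $\nu=2\rho_L$, and $K$ and $\hat G_X$ have a common maximal torus. If $X$ is also wavefront, one can arrange that $K\subset\hat G_X$.*

Theorem A follows by applying Theorems B and C to the identity components of the stabilizers of points of $X(F)$. Passing to a finite cover of $X$ does not change $L$, $\hat G_X$ or the wavefront property.

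**Examples.**

* For split $E_8$ and $H$ of type $E_7A_1$, the group $\hat G_X$ is $F_4$ [KS]. Every distinguished representation has its parameter in $F_4$, up to the twist by $2\rho_L$.
* Let $G=\operatorname{Res}_{E/F}H_E$, with $E/F$ quadratic and $H$ split over $E$. Then $\delta=0$, the weight monoid is $\{(\lambda,\lambda)\}$, and $K\subset \hat H\times\hat H$ is the graph of the Chevalley involution. So the parameter $W_E\to\hat H$ of an $H(F)$-distinguished representation of $H(E)$ is conjugate self-dual. It extends to $W_F$, with values in an extension of $\operatorname{Gal}(E/F)$ by $\hat H$. This is the descent predicted by Prasad [Pr], although we do not compute the class of the extension.
* For $\mathrm{GL}_n\subset \mathrm{SO}_{2n+1}$, the standard non-wavefront example of [SV], one has
$$\delta(a_1,\dots,a_n)=-\int_0^\infty\Big(\sum_{|a_i|>t}\operatorname{sgn}a_i\Big)^2dt .$$
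The weight monoid is therefore generated by $\omega_2,\omega_4,\dots$, and distinguished parameters factor through $K=\mathrm{Sp}_{2\lceil n/2\rceil}\times \mathrm{Sp}_{2\lfloor n/2\rfloor}$.

**Previous work.** For general $X$, the factorization was known for unramified representations [Sa]. An element-by-element version for the $L^2$-spectrum was deduced from Arthur's conjectures and further hypotheses in [SV, §16.3]. The full Plancherel conjecture is known for particular families, for example in [GG, BP, LO]. Takeda [Ta] formulated conjectures for all distinguished representations of symmetric spaces and verified the factorization for the trivial representation. Takaya and Lin [TL] derived a statement of this kind for parameters of Langlands–Shahidi type, assuming the categorical local Langlands correspondence and the normalized period conjecture. I know of no earlier unconditional result for arbitrary ramified representations in this generality.

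**What is not proved.** Fargues–Scholze parameters do not record the monodromy operator, and we say nothing about it. We do not prove boundedness of the parameters in the $L^2$-spectrum, or membership in Arthur packets. Non-reductive $H$ is not treated.

**Method.** A version of the Plancherel algebra of [BZSV, §8] (see also [BFN]) acts on the period sheaf on $\mathrm{Bun}_G$. Over function fields, such correspondences appear in [LW]. We show that this action forces $\varphi_\pi$ to fix a point of the closed orbit in the spectrum of the algebra. To find that orbit, we prove that classes of extreme degree pair nondegenerately. This uses the decomposition theorem on the quasi-map spaces of [GN].

## 2. Classes acting on the period sheaf

Let $C$ be the completion of $\bar F$. Let $\Lambda$ be the ring of integers of a large finite extension of $\mathbb Q_\ell$. We use $\ell$-adically complete étale sheaves of $\Lambda$-modules on v-stacks over $\overline{\mathbb F}_q$ [Sc, §26]. Unless stated otherwise, Hom groups are tensored with $\overline{\mathbb Q}_\ell$. The two projections of a Hecke stack are $h_1,h_2$.

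We use the following results of [FS, VI and IX].

* Each $V\in\operatorname{Rep}(\hat G^I)$ gives a Satake sheaf $S_V$ on the local Hecke stack over $(\operatorname{Spd}C)^I$, compatibly with convolution and fusion. Its cohomology along the fibres $\mathrm{Gr}_G$ of $h_2$ is $V$.
* For $V\in\operatorname{Rep}{}^LG$, the sheaf $S_V$ descends to $\mathrm{Div}^1=\operatorname{Spd}C/W_F$. An element $w$ acts on its cohomology by $\varrho(|w|^{1/2})\bar w$. Here $\bar w\in Q$ is the image of $w$, and $\varrho$ is, up to sign, the cocharacter giving the cohomological grading.
* For $A\in D(\mathrm{Bun}_G)$, the object $T_VA=h_{2*}(h_1^*A\otimes S_V)$ is pulled back from $\mathrm{Bun}_G$. It carries a $W_F^I$-action if $V\in\operatorname{Rep}({}^LG^I)$.
* The resulting excursion operators are compatible with change of coefficients. On the open stratum $\mathrm{Bun}_G^1=[*/G(F)]$ they give elements of the Bernstein centre, which define $\varphi_\pi$. These parameters are compatible with parabolic induction and with class field theory for tori.

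We also use that pullback along $Y\times\operatorname{Spd}C\to Y$ is fully faithful for every small v-stack $Y$ [Sc, Theorem 19.5].

Let $i$ be the map from the local Hecke stack of $H$ to that of $G$, over $\operatorname{Spd}C$. The sheaf $i^*S_V$ is supported on finitely many Schubert cells, so its support is proper over $BL^+H$. Define
$$\mathcal K_V=h_{2*}i^*S_V\in D(BL^+H),\qquad A_{V,k}=\operatorname{Hom}(\mathcal K_V,\Lambda[-k]).$$
Let $f:\mathrm{Bun}_H\to\mathrm{Bun}_G$ be the natural map and put $P=f_*\Lambda$. We make three constructions.

**The functional $\kappa$.** For $b\in A_{V,k}$, let $\kappa(b)\in V^*$ be the composite
$$V=H^\bullet(\mathrm{Gr}_G,S_V)\to H^k(\mathrm{Gr}_H,i^*S_V)\xrightarrow{b}\mathbb C.$$

**The operator $c$.** The object $f^*T_VP$ is computed by cohomology over the $G$-modifications of an $H$-bundle. Restrict to $H$-modifications, apply the counit $f^*P\to\Lambda$, and then apply $b$. This gives $f^*T_VP\to\mathcal K_V|_{\mathrm{Bun}_H}\to\Lambda[-k]$. Full faithfulness and adjunction turn it into
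$$c(b):T_VP\to P[-k].$$

**The product.** Let $b'\in A_{V',k'}$. The complex $\mathcal K_{V\otimes V'}$ is the cohomology of the space of chains $\mathcal E_0\dashrightarrow\mathcal E_1\dashrightarrow\mathcal E_2$ of $G$-modifications whose composite is an $H$-modification. The coefficients are $S_{V'}$ on the first arrow and $S_V$ on the second. Restrict to chains of $H$-modifications, integrate over $\mathcal E_0$ using $b'$, and then over $\mathcal E_1$ using $b$. This defines $b\star b'\in A_{V\otimes V',k+k'}$.

**Proposition 2.1.**

1. *$c$ and $\kappa$ are natural in $V$, and are $W_F$-equivariant for $V\in\operatorname{Rep}{}^LG$.*
2. *$c(b\star b')=c(b)\circ T_V(c(b'))$.*
3. *$\kappa(b\star b')=\kappa(b)\otimes\kappa(b')$.*
4. *$c(b\star b')=c(b'\star b)$ under $V\otimes V'\cong V'\otimes V$.*
5. *$A_{\mathbf 1,0}=\mathbb C$, and $c(b)=\kappa(b)\,\mathrm{id}_P$ on this space.*

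*Proof.* Parts (1) and (5) follow from the definitions. Both sides of (2) are obtained by restricting to chains of $H$-modifications and then applying the counit, $b'$ and $b$.

For (3) and (4), place the two modifications at independent legs. The same constructions give morphisms
$$V\otimes V'\to\Lambda\ \text{ on }(\operatorname{Spd}C)^2,\qquad f^*T_{V\boxtimes V'}P\to\Lambda[-k-k']\ \text{ on }\mathrm{Bun}_H\times(\operatorname{Spd}C)^2 .$$
There is one of each for either order of the two modifications. Their restrictions to the diagonal are the maps in (3) and (4).

All sources and targets are constant along $(\operatorname{Spd}C)^2$. By full faithfulness, so are the morphisms. We may therefore compare them at a geometric point where the legs are distinct. There the local Hecke stacks are products, and either order gives the external product of $b$ and $b'$. ∎

*Signs.* Classes of odd degree belong to Satake sheaves of odd parity, by Proposition 3.1(a) below. The Koszul sign in (4) is thus cancelled by the usual sign in the commutativity constraint of the Satake category [FS, VI.9]. A different ordering convention would introduce $(-1)^{kk'}$ in (3). Multiplying $\kappa$ by $\sqrt{-1}$ on odd classes removes it.

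## 3. Extreme classes pair nondegenerately

Let $V=V_\lambda$ be irreducible. Composing $b\star b'$ with the coevaluation $\mathbf 1\to V\otimes V^*$ gives a pairing
$$\langle\ ,\ \rangle:A_{V,k}\times A_{V^*,-k}\to A_{\mathbf 1,0}=\mathbb C.$$
An *$H$-weight* of a representation of $\hat G$ is a weight lying in $X_*(T_H)$.

**Proposition 3.1.**

(a) *$A_{V,k}$ is finite-dimensional. It vanishes unless $k\equiv d_G(\lambda)\bmod 2$ and $k\le\delta(\mu)$ for some $H$-weight $\mu$ of $V$.*

(b) *Suppose $\delta\le k$ on the $H$-weights of $V$, and $\delta\le2k$ on those of $V\otimes V^*$. Then the pairing has rank*
$$N(\lambda,k)=\#\{\mu\in X_*(T_H)/W_H:\ \mu^+=\lambda,\ \delta(\mu)=k\}.$$

### 3.1. Reduction to $\mathbb C[[t]]$

The groups $A_{V,k}$ and their pairing can be defined for any version of the affine Grassmannian. The coevaluation is unique up to a scalar, so the rank is unambiguous. We show that the dimensions and ranks do not depend on the version. For related comparisons see [Ba, LH].

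Over a finite extension $F_1$ of $F$, the inclusion $H\subset G$ extends to a homomorphism $\mathbf H\to\mathbf G$ of split reductive $\mathcal O_{F_1}$-groups, compatible with split maximal tori. Indeed, take a split model $\mathbf H$. The bounded group $\mathbf H(\mathcal O^{\rm ur})$ fixes a rational point of the building of $G$. That point becomes hyperspecial after a finite extension, and defines $\mathbf G$. The homomorphism extends because $\mathbf H$ is smooth and $\mathbf H(\mathcal O^{\rm ur})$ is dense in its special fibre. We do not need the extension to be a closed immersion.

*From $B_{\rm dR}^+$ to Witt vectors.* Let $F'/F_1$ be finite, and form the Hecke stacks for $F'$ over $\operatorname{Spd}\mathcal O_C$. Their generic fibres are those of §2, independently of $F'$. Their special fibres are defined by the ramified Witt vectors $W_{\mathcal O_{F'}}$. Restriction to either fibre is an equivalence on universally locally acyclic (ULA) sheaves [FS, VI.6.7].

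The ULA property can be tested on the sections given by cocharacters [FS, VI.6.5]. Hence $i^*S_V$ is ULA, and so is $\mathcal K_V$. The formation of $\mathcal K_V$ and of $\star$ commutes with base change, by properness. So the groups and pairings agree on the two fibres. On the special fibre they may be computed with perfect schemes [Sc, §27].

*From Witt vectors to equal characteristic.* Fix $\lambda$ and $k$. The groups and the pairing are computed from a finite diagram of perfect schemes. It consists of Schubert varieties, two-step convolution varieties, and torsors over them under jet groups of a fixed order.

Choose faithful representations of $\mathbf G$ and $\mathbf H$. These schemes then become spaces of chains of lattices at bounded distance from a standard lattice, with frames modulo a fixed power of the uniformizer $\varpi$. They are defined by taking closures of orbits of jet groups. Thus the diagram depends only on the $\mathcal O_{F_1}$-algebra scheme $W_{\mathcal O_{F'}}/\varpi^n$, for some $n$ independent of $F'$.

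Take $F'/F_1$ totally ramified of degree at least $n$. Then $W_{\mathcal O_{F'}}(R)/\varpi^n=R[t]/t^n$ for perfect $R$. So the diagram is the perfection of the corresponding diagram for $\overline{\mathbb F}_q[[t]]$.

*From characteristic $p$ to characteristic zero.* Use the ordinary affine Grassmannians of $\mathbf H$ and $\mathbf G$ over the strict henselization of $\mathcal O_{F_1}$. The Satake sheaves are ULA there, so the first comparison applies again.

For the rest of §3 we therefore work with complex groups and $\mathbb C[[t]]$.

### 3.2. Degrees

The cell $\mathrm{Gr}_H^\mu$ has dimension $d_H(\mu)$ and is paved by affine spaces. The cohomology sheaves of $i^*S_V$ on it are constant, and vanish unless $\mu$ is a weight of $V$. They lie in degrees congruent to $d_G(\lambda)$ modulo $2$ and at most $-d_G(\mu)$. The degree $-d_G(\mu)$ occurs exactly when $\mu^+=\lambda$, and then with rank one.

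By parity, $H^\bullet(\mathrm{Gr}_H,i^*S_V)$ is the sum of the compactly supported cohomologies of the cells. The cell $\mu$ contributes in degrees at most $\delta(\mu)$. In degree $\delta(\mu)$ it contributes a line if $\mu^+=\lambda$, and nothing otherwise.

Since $H^{\rm odd}(BH)=0$, the complex $\mathcal K_V$ is a sum of shifted constant sheaves. This proves (a). Under the hypothesis of (b), it also gives
$$A_{V,k}=H^k(\mathrm{Gr}_H,i^*S_V)^*,\qquad\dim A_{V,k}=N(\lambda,k).$$
It remains to show that each nonzero $b\in A_{V,k}$ pairs nontrivially with some class.

### 3.3. The decomposition theorem

Let $\mathcal B=\mathrm{Bun}_H(\mathbb P^1)$, which is smooth and equidimensional. Let $\mathcal M$ be the ind-algebraic stack of $G$-bundles on $\mathbb P^1$ with a reduction to $H$ away from $0$. Since $H\backslash G$ is affine, $\iota:\mathcal B\to\mathcal M$ is a closed immersion. Put $\mathcal P=\iota_*\mathbb C$, and shift the perverse $t$-structure so that $\mathcal P$ is perverse.

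The Hecke operators $T_V$ at $0$ act on sheaves on $\mathcal M$, and $T_{V^*}$ is adjoint to $T_V$. Proper base change gives $\iota^*T_V\mathcal P=\mathcal K_V|_{\mathcal B}$. As in §2, we obtain maps $c(b):T_V\mathcal P\to\mathcal P[-k]$ satisfying Proposition 2.1(2).

*Step 1: $c(b)$ has a section.* The complex $T_V\mathcal P$ is a projective direct image of the intersection complex of a bundle of Schubert varieties over $\mathcal B$. Apply the decomposition theorem and relative hard Lefschetz on smooth charts. Deligne's splitting criterion, for a relatively ample line bundle, then gives
$$T_V\mathcal P\cong\bigoplus_j\mathcal P_j[-j],\qquad \mathcal P_j\cong\mathcal P_{-j},$$
with each $\mathcal P_j$ perverse and locally semisimple.

If $\mathcal P_j\ne0$, then
$$0\neq\operatorname{Hom}(T_V\mathcal P,T_V\mathcal P[-2j])=\operatorname{Hom}(\mathcal K_{V^*\otimes V}|_{\mathcal B},\mathbb C[-2j]).$$
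By §3.2 and the hypothesis, $\mathcal K_{V^*\otimes V}$ lies in degrees at most $2k$. Hence $j\le k$.

It follows that $c(b)$ is induced by a map $\mathcal P_k\to\mathcal P$. This map is nonzero on every component of $\mathcal B$, because $b$ is a nonzero functional on the fibre cohomology. So it is surjective. It remains surjective on the canonical summand of $\mathcal P_k$ supported on $\mathcal B$. That summand is also a summand of $\mathcal K_V|_{\mathcal B}[k]$, so it is constant on each component. The surjection therefore splits, giving $s:\mathcal P[-k]\to T_V\mathcal P$ with $c(b)s=\mathrm{id}$.

*Step 2: the section comes from local classes.* By adjunction, $s=T_V(s')\circ\mathrm{coev}$ for some $s':T_{V^*}\mathcal P\to\mathcal P[k]$. Such maps are cohomology classes on the global Hecke stack of $H$, with coefficients in
$$\mathcal N=R\mathcal Hom(i^*S_{V^*},h_2^!\mathbb C).$$
This complex is pulled back from the local Hecke stack. Its $!$-restrictions to the strata have constant cohomology sheaves of one parity. As in §3.2, $h_{1*}\mathcal N$ on $BH$ is then a sum of shifted constant sheaves.

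Consequently the global cohomology is spanned by products of local classes with classes $h_1^*z$, where $z\in H^\bullet(\mathcal B)=\operatorname{End}^\bullet(\mathcal P)$. In other words,
$$s'=\sum_j c(b_j)\circ T_{V^*}(z_j)$$
with $b_j\in A_{V^*,\bullet}$ and $z_j\in H^\bullet(\mathcal B)$ homogeneous. Therefore
$$\mathrm{id}=c(b)s=\sum_j c\big((b\star b_j)\circ\mathrm{coev}\big)\circ z_j .$$
In each term both factors have nonnegative cohomological degree, so both have degree zero. Thus $\langle b,b_j\rangle\ne0$ for some $b_j\in A_{V^*,-k}$. This proves Proposition 3.1. ∎

## 4. The factorization

We return to the setting of §2.

### 4.1. Construction of ${}^LK$ and $\nu$

Let $B\subset\mathcal O(\hat G)$ be spanned by the functions $g\mapsto\langle g\kappa(b),y\rangle$, for all $V$, all $b\in A_{V,k}$ and all $y\in V$. By Proposition 2.1 it is a subalgebra. It is stable under the action of $\mathcal G={}^LG\times\mathbb G_m$ on $\hat G$ given by
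$$(g\sigma,t)\cdot x=g\,\sigma(x)\,\varrho(t)^{-1}.$$
Let $\epsilon:B\to B^{\hat G}=\mathbb C$ be the Reynolds operator. Then $J=\{a:\epsilon(aB)=0\}$ is the unique maximal proper $\hat G$-stable ideal of $B$. In particular it is $\mathcal G$-stable.

**Lemma 4.1.** *$O=\operatorname{Spec}(B/J)$ is a homogeneous space $\hat G/K$, with $K$ reductive.*

*Proof.* The algebra $B/J$ has countable dimension, so it has a $\mathbb C$-point. This gives an equivariant map $B/J\to\mathcal O(\hat G)$, which is injective by the maximality of $J$. Let $K$ be the group of right translations fixing the image pointwise.

Choose a finitely generated $\hat G$-subalgebra $B'\subset B/J$ with the same fixing group. Its spectrum has dense orbit $\hat G/K$. The ideal of the boundary generates the unit ideal in $B/J$, hence in some finitely generated $\hat G$-subalgebra $B''\supset B'$. Then $\operatorname{Spec}B''$ maps to $\hat G/K$ and has $\hat G/K$ as a dense orbit, so it equals $\hat G/K$. Thus $B/J\subset\mathcal O(\hat G/K)=B''$. Finally, $K$ is reductive by Matsushima's criterion. ∎

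Let $S\subset\mathcal G$ be the stabilizer of the base point of $O$. It is an extension of $Q\times\mathbb G_m$ by $K$, so it is reductive. There is a unique rational cocharacter $(\nu,\mathrm{id})$ of the centre of $S^0$ with $\nu$ orthogonal to $\operatorname{Lie}K$. By uniqueness it is central in $S$. Put ${}^LK=S\cap{}^LG$. After moving the base point, $\nu$ is a dominant cocharacter of $\hat T$.

Theorem B(1) now says that $w\mapsto(\varphi_\pi(w),|w|^{1/2})$ is conjugate into $S$.

### 4.2. Relations among excursion operators

Fix $\gamma_1,\dots,\gamma_n\in W_F$. Let $\Theta\in\mathcal O(\mathcal G^n)^{\mathcal G}$ vanish on $S^n$. The function
$$\Theta_\gamma(g_1,\dots,g_n)=\Theta\big((g_j\bar\gamma_j,|\gamma_j|^{1/2})_j\big)$$
defines an excursion operator.

**Proposition 4.2.** *This excursion operator is nilpotent on $P$.*

*Proof.* Choose $V\in\operatorname{Rep}{}^LG$ and a finite sum $\mathcal A$ of spaces $A_{V,k}$ such that $U=V\otimes\mathcal A$ generates $B/J$. Regard $\kappa$ as a point $v\in U^*$. Then $O$ embeds in $U^*$ as a closed orbit contained in $\overline{\hat Gv}$.

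Let $\mathbb G_{\rm gr}=\mathbb G_m$ act on $U^*$ through the grading of $\mathcal A$. It acts on $v$ as $\varrho^{\pm1}$ does, so it preserves $\hat Gv$ and $O$. Put
$$\Phi=\{x\in U^*: u(x)=u(v)\text{ for all }u\in(\operatorname{Sym}U)^{\hat G\times\mathbb G_{\rm gr}}\}.$$
This is a fibre of the invariant-theoretic quotient, and its unique closed orbit is $O$.

Let $\Gamma$ be the Zariski closure of the image of $W_F$ in $\mathrm{GL}(\mathcal A)\times Q\times\mathbb G_m$, the last coordinate being $|w|^{1/2}$. The group $\hat G\rtimes\Gamma$ acts on $U^*$ and maps to $\mathcal G$. Equivariance of $\kappa$ says that $(\varrho(|w|^{1/2}),w)$ fixes $v$. Hence $\hat G\rtimes\Gamma$ preserves $\Phi$ and acts on $O$ through $\mathcal G$. Define
$$Z=\{(g_1,\dots,g_n,x)\in\hat G^n\times\Phi:\ (g_j,\gamma_j)x=x\text{ for all }j\}.$$

*Step 1: $\Theta_\gamma$ vanishes on $Z$.* Given a point of $Z$, let $R$ be the Zariski closure of the group generated by the $(g_j,\gamma_j)$. Let $R_0$ be a Levi subgroup of $R$. It fixes $x$. The reductive group $\hat GR_0\times\mathbb G_{\rm gr}$ acts on $\Phi$ with unique closed orbit $O$. By Luna's slice theorem [Lu], every stabilizer in $\Phi$ is conjugate into a stabilizer in $O$. So the image of $R_0$ in $\mathcal G$ is conjugate into $S$.

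An invariant function on $\mathcal G^n$ takes the same value on a tuple and on its semisimplification. Here the semisimplification is obtained by projecting $R$ to $R_0$. Thus $\Theta_\gamma$ vanishes at the given point.

*Step 2: the equations of $Z$ hold on $P$.* We use Drinfeld's regular representation construction, as in [LZ]. Since $\operatorname{Rep}\hat G$ is semisimple, there is a rational representation $E$ with
$$\operatorname{Hom}_{\hat G}(Y,E)=\bigoplus_k\operatorname{Hom}(T_YP,P[-k]).$$
The rule $e\cdot e'=e\circ T_Y(e')$ makes $E$ an associative $\hat G$-algebra, with $E^{\hat G}=\operatorname{End}^\bullet(P)$.

For $\gamma\in W_F$ and $Y\in\operatorname{Rep}{}^LG$, consider the morphism
$$\mathrm{ev}\circ(1,\gamma):T_{Y^*\otimes Y}P\to P.$$
It gives a map from the matrix coefficients $Y^*\otimes Y$ to $E$. By naturality and fusion, these maps form an algebra homomorphism $\mathcal O(\hat G\bar\gamma)\to E$. Its image is central, because the morphisms are natural in $P$ and are compatible with adding further legs. The homomorphisms for $\gamma_1,\dots,\gamma_n$ together send an invariant function to its excursion operator.

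The operators $c(b)$ give an equivariant map $U\to E$. By Proposition 2.1(4), it extends to $\operatorname{Sym}U$. Altogether we obtain a homomorphism
$$\mathcal O(\hat G^n\times U^*)\to E.$$
It kills the equations $(g_j,\gamma_j)x=x$, since they express the identities $c(\gamma_jb)\circ\gamma_j=c(b)$ of Proposition 2.1(1).

It also kills the equations of $\Phi$. Indeed, by Proposition 2.1(2), an invariant $u$ of degree zero maps to $c(b_u)$ for a class $b_u\in A_{\mathbf 1,0}$. By parts (3) and (5), $c(b_u)=\kappa(b_u)\,\mathrm{id}=u(v)\,\mathrm{id}$.

Step 1 and the Nullstellensatz now show that a power of $\Theta_\gamma$ maps to zero. ∎

### 4.3. Proof of Theorem B(1)

Take a power of $\Theta_\gamma$ and multiply it by a power of $\ell$. This gives an excursion operator $z$, defined over $\Lambda$, that vanishes on $P$ integrally. Hence $z$ kills
$$\operatorname{Hom}(A,P/\ell^m)=\operatorname{Hom}(f^*A,\Lambda/\ell^m)$$
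for all $A$ and $m$, where Hom is now taken integrally.

Let $A$ be the extension by zero of a smooth $(\Lambda/\ell^m)$-representation $\tau$ of $G(F)$. Points of $f^{-1}(\mathrm{Bun}^1_G)$ have trivial Newton point, so they are semistable. Therefore $\mathrm{Bun}_H^1$ is open and closed in this preimage [FS, III.4.5]. It follows that $\operatorname{Hom}_{H(F)}(\tau,\Lambda/\ell^m)$ is a functorial direct factor of the group above.

By Frobenius reciprocity, $z$ kills $C^\infty(H(F)\backslash G(F),\Lambda/\ell^m)$ for every $m$. At each pro-$p$ level, $z$ acts by a fixed element of the Hecke algebra over $\Lambda$. So $z$ also kills the complex representations $C^\infty(H(F)\backslash G(F))$ and $L^2(H(F)\backslash G(F))$. It therefore kills every $\pi$ that occurs on $H\backslash G$.

For such a $\pi$, every invariant function vanishing on $S^n$ thus vanishes on the tuple $(\varphi_\pi(\gamma_j),|\gamma_j|^{1/2})_j$. The map $S^n/\!/S\to\mathcal G^n/\!/\mathcal G$ is finite [Vi], so the class of this tuple lies in its image.

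Choose the $\gamma_j$ so that the tuple generates the image of $W_F$. This is possible because inertia has finite image. A tuple has closed orbit exactly when the group it generates has reductive closure [Ri]. Since $\varphi_\pi$ is semisimple, our tuple is therefore $\mathcal G$-conjugate into $S^n$. As $\mathcal G=\hat GS$, it is $\hat G$-conjugate into $S^n$. ∎

## 5. Determination of $K$ and $\nu$

Let $m(\lambda,k)$ be the dimension of the $k$-eigenspace of $\nu$ on $V_\lambda^K$. By Proposition 2.1, $\langle b,b'\rangle$ is the contraction of $\kappa(b)$ with $\kappa(b')$. Schur orthogonality then identifies the rank of this pairing with the multiplicity of $V_\lambda$ in degree $k$ of $B/J=\mathcal O(\hat G/K)$.

The grading on $\mathcal O(\hat G/K)$ is right translation by $\nu^{\pm1}$. So this multiplicity is $m(\lambda,k)$ or $m(\lambda^*,k)$, according to the sign. Since $\delta$ is even, Proposition 3.1 gives the following in either case.

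**(5.1)** If $m(\lambda,k)\neq0$, then $k\le\delta(\mu)$ for some $H$-weight $\mu$ of $V_\lambda$.

**(5.2)** Under the hypothesis of Proposition 3.1(b), $m(\lambda,k)=N(\lambda,k)$.

Since $\nu\perp\operatorname{Lie}K$, some positive multiple $\theta$ of $\nu$ is a character of $M$ that is trivial on $K$.

**Proof of B(2).** Let $a\ge0$ be the least number with $\delta(\mu)\le a|\mu|$ for all $\mu$. The highest weight vector of $V_\theta$ is $K$-fixed. So (5.1) gives $(\nu,\theta)\le a|\theta|$, and hence $|\nu|\le a$. This settles the case $a=0$.

Suppose $a>0$. The function $\delta$ is linear on each cone of a rational fan. On such a cone, a positive maximum of $\delta(\mu)/|\mu|$ is attained on a single ray, namely that through the projection of the gradient onto the cone. Thus the maximizers form finitely many rational rays.

Let $\mu_0$ be an integral maximizer, and put $\lambda=\mu_0^+$ and $k=a|\lambda|$. The weights of $V_\lambda$ have norm at most $|\lambda|$, and those of $V_\lambda\otimes V_\lambda^*$ have norm at most $2|\lambda|$. So (5.2) applies and gives $m(\lambda,k)\ge1$. Hence
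$$a|\lambda|=k\le(\nu,\lambda)\le|\nu||\lambda|\le a|\lambda|.$$
All these are equalities, which proves (2). Applying this to $-\mu_0$ also gives $\nu^*=\nu$. ∎

**Proof of B(3).** Let $\eta$ be $M$-dominant. Put $\lambda=\eta+n\theta$ and $k=(\nu,\lambda)$. We claim that (5.2) applies for $n$ large. This is clear if $a=0$, so assume $a>0$.

Let $\mu_0$ be a maximizer with $|\mu_0|=a$, so that $\mu_0^+=\nu$. For $|\xi|\le 1$ and $t\ge0$ uniformly small, $\delta(\mu_0+t\xi)$ is affine in $t$. Comparing its derivative with that of $a|\mu_0+t\xi|$ gives
$$\delta(\mu)\le(\mu_0,\mu)\le(\nu,\mu^+)$$
on a conical neighbourhood of $\mu_0$. By compactness there is $\varepsilon>0$ such that every $\mu$ satisfies
$$\delta(\mu)\le(\nu,\mu^+)\quad\text{or}\quad\delta(\mu)\le(a-\varepsilon)|\mu|.$$
For $n$ large we have $(a-\varepsilon)|\lambda|\le k$. Also $(\nu,\lambda+\lambda^*)=2k$. The claim follows.

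The $k$-eigenspace of $\nu$ on $V_\lambda$ is the irreducible $M$-representation $V^M_\eta\otimes n\theta$. Therefore, for $n$ large,
$$\dim(V^M_\eta)^K=N\big(\eta+n\theta,(\nu,\eta+n\theta)\big).\tag{5.3}$$
The lattice $X_*(T_H)$ is saturated in $X_*(T)$, so $N(r\lambda,rk)=N(\lambda,k)$ for every integer $r\ge1$. Thus
$$\dim(V^M_{r\eta})^K=\dim(V^M_\eta)^K.\tag{5.4}$$
Two independent highest weight vectors of the same weight in the domain $\mathcal O(M/K)$ would give $r+1$ independent monomials of degree $r$. This would contradict (5.4). So $\mathcal O(M/K)$ is multiplicity-free, and $K$ is spherical in $M$. Now (5.3) proves (3).

By (5.4), the weight lattice of $M/K$ is saturated in $X^*(\hat T)$. This means that $K\cap B_M$ is connected for a Borel subgroup $B_M\subset M$ in general position. The quotient $K/(K\cap B_M)$ is open in the flag variety of $M$, hence irreducible. So $K$ is connected. This completes the proof of Theorem B. ∎

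## 6. Spherical varieties: the torus and the cocharacter

Assume $X$ is spherical. The pair $(K,\nu)$ depends only on $(G,H)$ over $\bar F$, so we may enlarge $F$. We assume that the groups are split and that the base point lies in the open Borel orbit.

Let $\mathfrak a_X^*$ be the rational span of the weights of Borel eigenfunctions on $X$, and let $\hat A\subset\hat T$ be the corresponding torus. We recall the following facts from [SV, §§2–3] and [KS].

* The stabilizer $P(X)=LU_X$ of the open Borel orbit meets $H$ in a group $L_0$ with $[L,L]\subset L_0\subset L$. The space $\mathfrak a_X^*$ is the annihilator of $X_*(T\cap L_0)$.
* The coroots orthogonal to $\mathfrak a_X^*$ are exactly those of $L$.
* $\hat G_X$ is connected reductive and commutes with $2\rho_L$. It has maximal torus $\hat A$, and its Weyl group is the little Weyl group $W_X$. Each of its root spaces lies in one root space of $\hat G$, or in the sum of two whose roots are orthogonal.

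As an $L_0$-module, $\mathfrak g/\mathfrak h$ is the sum of $\mathfrak u_X$ and a trivial module. This has two consequences. First, $\rho-\rho_L\in\mathfrak a_X^*$, since $H$ acts on $\mathfrak g/\mathfrak h$ with determinant one. Second, $\delta=d_L$ on $X_*(T\cap L_0)$. Evaluating at the rational cocharacter $2\rho_L$ and using B(2) gives
$$|\nu|\ge|2\rho_L|.\tag{6.1}$$
Note also that the $W$-orbit of the coset $q^{\rho_L}\hat A=q^\rho\hat A$ is stable under inversion.

**Lemma 6.1.** *After conjugation, $\nu=2\rho_L$ and $\hat A$ lies in a maximal torus $T_K\subset\hat T$ of $K$.*

*Proof.* Choose regular Borel eigenfunctions $f_j$ on $X$ whose weights span $\mathfrak a_X^*$. For $\operatorname{Re}s_j>0$, the function $\prod|f_j|^{s_j}$ on $G(F)$ is continuous, nonzero, left $H(F)$-invariant and right Borel-equivariant. Integration against it over the flag variety gives a nonzero $H(F)$-invariant functional on an unramified principal series. So some irreducible subquotient is distinguished.

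Up to $W$, the resulting Satake parameters are Zariski dense in $q^{\rho_L}\hat A$. By B(1), this irreducible coset lies in a $W$-conjugate of $\nu(q^{1/2})T_K$. After conjugation, $\hat A\subset T_K$ and $2\rho_L-\nu\in X_*(T_K)_{\mathbb Q}$. As $\nu\perp X_*(T_K)$, we get
$$|2\rho_L|^2=|\nu|^2+|2\rho_L-\nu|^2.$$
Now (6.1) gives $\nu=2\rho_L$. ∎

**Lemma 6.2.** *$T_K=\hat A$.*

*Proof.* Choose positive roots for which $\nu$ is dominant. In this proof $q$ denotes a large prime for which the pair $(G,H)$ has a split reductive model over $\mathbb Z_q$. There are infinitely many such primes, by spreading out.

For $\psi\in\mathbb C[\hat T]^W$, let $I_q(\psi)$ be the integral over $H(\mathbb Q_q)$ of the spherical Hecke function with Satake transform $\psi$. Here $H(\mathbb Z_q)$ has volume one. By [Sa, Theorems 1.2.1 and 1.3.1], the spherical Hecke algebra acts on $C_c^\infty(X(\mathbb Q_q))^{G(\mathbb Z_q)}$ through restriction to $q^{\rho_L}\hat A$. Hence
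$$I_q(\psi)=0\quad\text{if $\psi$ vanishes on }q^{\rho_L}\hat A.\tag{6.2}$$

Let $\chi_\lambda$ be the character of $V_\lambda$. By the Lusztig–Kato formula [Ka], its Hecke function is supported on the double cosets of the weights $\mu$ of $V_\lambda$. Its value there is $q^{-d_G(\mu)/2}(1_{\mu^+=\lambda}+O(q^{-1}))$. The double coset of $\mu$ in $H$ has volume $q^{d_H(\mu)}(1+O(q^{-1}))$. So for $\lambda=\eta+n\theta$ with $n$ fixed and large, §5 gives
$$I_q(\chi_\lambda)=q^{(\nu,\lambda)/2}\big(\dim(V^M_\eta)^K+o(1)\big)\qquad(q\to\infty).\tag{6.3}$$

Suppose $T_K\ne\hat A$. Choose $g\in\mathbb C[\hat T]^W$ that vanishes on $\hat A$ but not on $T_K$. Multiplying by its conjugate, we may assume $g\geq 0$ on the compact torus. Its average over a maximal compact subgroup $K_c\subset K$ is then positive. Put
$$g_q=g\prod_{\theta'\in W\theta\smallsetminus\{\theta\}}\big(1-q^{(\theta'-\theta,\nu)/2}e^{\theta'}\big)=\sum_\eta c_\eta(q)\chi^M_\eta .$$
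This function is $W_M$-invariant, and $g_q\to g$ as $q\to\infty$. For $n$ fixed and large, set
$$\psi_q=\sum_\eta c_\eta(q)\,q^{-(\nu,\eta)/2}\chi_{\eta+n\theta}.$$
The Weyl character formula gives
$$\psi_q(t)=\sum_{w\in W_M\backslash W}\frac{g_q(q^{-\rho_L}\,wt)\;e^{n\theta}(wt)}{\prod_{\alpha>0,\ \alpha\notin\Phi(M)}(1-e^{-\alpha}(wt))}.$$
Take $t\in q^{\rho_L}\hat A$ generic. It is regular, so no denominator vanishes. The term $w=1$ vanishes because $g$ vanishes on $\hat A$. Every other term vanishes because of the factor with $\theta'=w\theta$. So $I_q(\psi_q)=0$ by (6.2).

On the other hand, (6.3) gives
$$q^{-n(\nu,\theta)/2}I_q(\psi_q)\longrightarrow\int_{K_c}g>0 .$$
This is a contradiction. ∎

## 7. Wavefront varieties: the roots

We now know that $K$ and $\hat G_X$ lie in $M=Z_{\hat G}(2\rho_L)$ and share the maximal torus $\hat A$. No root of $M$ is trivial on $\hat A$, so $Z_M(\hat A)=\hat T$. The Weyl group $W_K$ therefore lies in the group $N$ of automorphisms of $\mathfrak a_X^*$ induced by elements of $W$.

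Assume $X$ is wavefront. This means that the image $\mathcal C$ of the dominant chamber in $\mathfrak a_X$ is a fundamental domain for $W_X$.

**Lemma 7.1.** *$N=W_X$, and so $W_K\subset W_X$.*

*Proof.* The dominant weights in $\mathfrak a_X^*$ span a cone with nonempty interior, since $X$ is affine. Choose a dominant $y\in\mathfrak a_X^*$ with trivial stabilizer in $N$. For $x\in\mathcal C$ and $n\in N$ we have $\langle ny,x\rangle\le\langle y,x\rangle$. So $\mathcal C$ lies in a fundamental domain for $N$. Since $W_X\subset N$, the two groups are equal. ∎

**Lemma 7.2.** *For every subtorus $D\subset\hat A$, the group $Z_K(D)$ acts on the flag variety of $Z_M(D)$ with finitely many orbits and connected stabilizers.*

*Proof.* First let $D=1$. The open orbit has connected stabilizers by §5. We use descending induction on the dimension of the orbit. Let $y$ lie in a non-open orbit. Some line $\mathbb P^1$ through $y$, attached to a simple root, has its generic point $y'$ in a larger orbit. Let $R\subset K$ be the stabilizer of this line. Its orbit $Ry'$ is irreducible and $R_{y'}=K_{y'}$ is connected, so $R$ is connected. The orbit $Ry$ is finite, so $K_y=R$ is connected.

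In general, the flag variety of $Z_M(D)$ is a component of the $D$-fixed locus in the flag variety of $M$. Each $K$-orbit meets this locus in finitely many $Z_K(D)$-orbits, by comparing tangent spaces. The stabilizers are centralizers of $D$ in connected solvable groups, so they are connected. ∎

For $r=3,4$, the image of $\mathrm{SO}_r$ in $\mathrm{PGL}_r$ acts on complete flags with generic stabilizer $(\mathbb Z/2)^2$. Lemma 7.2 rules out these two actions.

Say that a root of $M$ lies *above* its restriction to $\hat A$.

**Lemma 7.3.** *Every root $\beta$ of $K$ is a root of $\hat G_X$, with the same coroot. Above it lies either one root of $M$, or two orthogonal roots whose span contains no other roots up to sign. In both groups, the root vector for $\beta$ has a nonzero component along each root above $\beta$.*

*Proof.* Let $D=(\ker\beta)^0$. By Lemma 7.1, $Z_K(D)$ and $Z_{\hat G_X}(D)$ both have semisimple rank one, and their coroots are proportional. These coroots are regular in $Z_M(D)$. By Lemma 7.2, $Z_M(D)$ has at most three positive roots. So it has type $A_1^r$ with $r\le3$, or type $A_2$.

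In type $A_1^r$, regularity forces both copies of $\mathfrak{sl}_2$ to project isomorphically to every factor. The description of the root spaces of $\hat G_X$ gives $r\le2$.

In type $A_2$, each copy is either principal or attached to the highest root. The principal case is excluded for $\hat G_X$ by the same description. It is excluded for $K$ by Lemma 7.2, since it gives the action of $\mathrm{SO}_3$. ∎

**Lemma 7.4.** *The roots of $M$ above the simple roots of $K$ are linearly independent.*

*Proof.* They lie in an open half-space, so it suffices to show that their pairwise inner products are nonpositive. Suppose that $\alpha_1,\alpha_2$ lie above distinct simple roots $\beta_1,\beta_2$ and that $(\alpha_1,\alpha_2)>0$. Then $\alpha_1-\alpha_2$ is a root.

Since $[\mathfrak k_{\beta_1},\mathfrak k_{-\beta_2}]=0$, the contribution of this pair to the bracket must cancel. So there are second roots $\alpha_j'$ above $\beta_j$ with
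$$x:=\alpha_1-\alpha_1'=\alpha_2-\alpha_2'.$$
The two planes $\Pi_j=\operatorname{span}(\alpha_j,\alpha'_j)$ are distinct, and each contains exactly two root lines. They meet in the line through $x$, which is not a root line. This cannot happen in a reducible root system of rank three. So the roots in $\Pi_1+\Pi_2$ form a system of type $A_3$, $B_3$ or $C_3$.

Put $D=(\ker\beta_1\cap\ker\beta_2)^0$, $K'=Z_K(D)$ and $M'=Z_M(D)$. The rank three system consists of roots of $M'$. By Lemma 7.2, $\dim K'/D$ is at least the number of positive roots of $M'$. Recall that $\beta_j^\vee=\alpha_j^\vee+\alpha_j'^\vee$. Up to symmetry, the cases are as follows.

* *Type $C_3$.* Here $\{\alpha_1,\alpha_1'\}=\{e_1-e_2,2e_3\}$. Their difference determines the plane, contradicting $\Pi_1\ne\Pi_2$.
* *Type $B_3$.* Here $\{\alpha_1,\alpha_1'\}=\{e_1-e_2,e_3\}$, and the short root above $\beta_2$ is $\pm e_1$ or $\pm e_2$. So $|\langle\beta_2,\beta_1^\vee\rangle|=1$, and the same holds with the indices exchanged. Thus $K'$ has type $A_2$ and $\dim K'/D=8$. But $B_3$ has nine positive roots.
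* *Type $A_3$.* The two pairs are $\{e_1-e_2,e_3-e_4\}$ and $\pm\{e_1-e_3,e_2-e_4\}$. Then $\beta_1\perp\beta_2$ and $\dim K'/D=6$. So $M'$ has type $A_3$, and $K'$ acts on its flag variety through $\mathrm{SO}_4$. This contradicts Lemma 7.2. ∎

**Proof of Theorem C.** Lemmas 6.1 and 6.2 give the first assertion. For the second, Lemmas 7.3 and 7.4 provide $t\in\hat T$ that carries each simple root space of $K$ to the corresponding root space of $\hat G_X$. The coroots agree, so $t$ also matches the opposite root spaces. Hence $tKt^{-1}\subset\hat G_X$. Conjugation by $t$ fixes $\nu$ and $\hat A$. This proves Theorem C, and with it Theorem A. ∎
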